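\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\mP}{\mathcal{P}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[A structure theorem for intermediate curvature]{Intermediate curvature and the Cheeger--Gromoll structure theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove splitting theorems for nonnegative $m$-intermediate curvature that do not assume a map to a torus. Let $n\le 7$ and $m^2-mn+m+n>0$. We show that a closed $n$-manifold with nonnegative $m$-intermediate curvature either has nonnegative Ricci curvature and universal cover $E\times\R^j$ with $j\ge m$, or all of its coverings have inductive dimension at most $m-1$ at a fixed scale. In particular, the universal cover of a closed $4$- or $5$-manifold with nonnegative bi-Ricci curvature splits unless the fundamental group is virtually free. It also follows that the torus in the known rigidity theorems, closed or noncompact, can be replaced by any enlargeable manifold. Finally, a complete orientable manifold of dimension at most five with nonnegative bi-Ricci curvature that contains an absolutely area-minimizing hypersurface with two ends is covered by $E\times\R^2$. This answers a question of Chen and Hong, and the dimension bound is sharp. All results hold under spectral curvature bounds.
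\end{abstract}

\maketitle

\section{Introduction}

The structure theorem of Cheeger and Gromoll \cite{CG} says that the universal cover of a closed manifold with nonnegative Ricci curvature is the product of a closed manifold and a Euclidean space. It has no topological hypothesis. Scalar curvature has a counterpart: if a closed manifold is too large to carry positive scalar curvature, then every metric of nonnegative scalar curvature on it is Ricci-flat, because any other could be deformed to a positive one (see \cite{Kazdan}).

Brendle--Hirsch--Johne \cite{BHJ} introduced a family of conditions between these two, and showed that $M^{n-m}\times\mathbb T^m$ has no metric of positive $m$-intermediate curvature for $n\le7$. Rigidity in the nonnegative case is due to Chu--Kwong--Lee \cite{CKL} for $n\le5$ and to Xu \cite{Xu} for $n=6$. S.~Chen \cite{Chen} extended the obstruction to manifolds with arbitrary ends, and J.~Chen and Hong proved the following noncompact splitting theorem.

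\begin{theorem}[{\cite[Theorem 1.3]{CH}}]\label{thm:CH}
Let $3\le n\le 7$, $1\le m\le n-1$ and $m^2-mn+m+n>0$. Suppose that a complete orientable manifold $N^n$ with nonnegative $m$-intermediate curvature has a proper map of nonzero degree to $M^{n-m}\times\mathbb T^{m-1}\times\R$, with $M$ closed. Then $N$ is isometrically covered by $E\times\R^m$, where $E$ is closed and has nonnegative Ricci curvature.
\end{theorem}

For strictly positive curvature there are obstructions that involve no torus \cite{Xu,MWY}. The rigidity theorems above, however, all rely on one, since it provides closed minimizers or minimizing cylinders to work with. For $1<m<n-1$ there is no known deformation that reduces the nonnegative case to the positive one. We recall the curvature condition.

\begin{definition}
If $e_1,\dots,e_n$ is an orthonormal basis of $T_xN$, let
\[
C_m(e_1,\dots,e_m)=\sum_{p=1}^m\sum_{q=p+1}^nR(e_p,e_q,e_p,e_q),
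\]
and let $C_m(x)$ be the minimum over all such bases. Thus $C_1$ is the least Ricci eigenvalue, $C_2$ is the least bi-Ricci curvature, and $2C_{n-1}$ is the scalar curvature. We say that $N$ has \emph{nonnegative spectral $(\gamma,m)$-intermediate curvature} if
\[
-\gamma\Delta u+C_mu\ge0
\]
for some smooth function $u>0$. For $\gamma=0$ this means $C_m\ge0$.
\end{definition}

Throughout the paper we assume
\begin{equation}\label{range}
\begin{gathered}
3\le n\le7,\qquad 1\le m\le n-1,\qquad m^2-mn+m+n>0,\\
0\le\gamma<\frac{2(m^2-mn+m+n)}{m^2-mn+2n-2}.
\end{gathered}
\end{equation}
The pairs $(n,m)$ are those of Theorem \ref{thm:CH}: all $m$ if $n\le5$, and $m\in\{1,n-2,n-1\}$ if $n=6,7$.

We have two aims. The first is a structure theorem for all closed manifolds with $C_m\ge0$. The second is a splitting theorem along a single minimizing hypersurface. For the first we need a notion of dimension at a given scale, modelled on large inductive dimension (compare \cite{Dr}). We write $N_s(K)$ for the closed $s$-neighborhood of a set $K$.

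\begin{definition}\label{def:thin}
Let $X$ be a complete Riemannian manifold, not necessarily connected, and let $L>0$. We call $X$ \emph{$(-1,L)$-thin} if it is empty. For $j\ge0$, we call $X$ \emph{$(j,L)$-thin} if for each compact $K\subset X$ there is a compact smooth domain $\Omega$ with $K\subset\Omega\subset N_L(K)$ such that $\partial\Omega$, with its induced metric, is $(j-1,L)$-thin.
\end{definition}

Thus $X$ is $(0,L)$-thin exactly when its components have diameter at most $L$. By induction, a $(j,L)$-thin manifold is also $(j+1,L)$-thin. If $E$ is closed, then $E\times\R^j$ is $(j,L)$-thin for some $L$ and $(j-1,L)$-thin for none. Our main result is the following.

\begin{theorem}\label{thm:main}
Assume \eqref{range}. Let $N^n$ be a closed connected manifold with nonnegative spectral $(\gamma,m)$-intermediate curvature. Then exactly one of the following holds.
\begin{enumerate}
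\item[(i)] $\Ric_N\ge0$, and the universal cover of $N$ is isometric to $E\times\R^j$ with $E$ closed and $j\ge m$.
\item[(ii)] There is $L$ such that every Riemannian covering of $N$ is $(m-1,L)$-thin.
\end{enumerate}
\end{theorem}

For $m=1$ and $\gamma=0$ this is the theorem of Cheeger and Gromoll, and for $m=n-1$ it reflects the scalar curvature alternative recalled above. To our knowledge it is new for all $2\le m\le n-2$.

\begin{corollary}\label{cor:main}
Let $N^n$ be as in Theorem \ref{thm:main}, with $n\le5$.
\begin{enumerate}
\item If $m=2$, then either $\pi_1(N)$ is virtually free or alternative {\rm(i)} holds.
\item If $m\in\{2,3\}$ and $H_i(\widetilde N;\Z)=0$ for all $i>n-m$, then {\rm(i)} holds.
\end{enumerate}
\end{corollary}

Under strictly positive curvature, the first statement follows from \cite{Xu,CLL}. The second is the rigidity form of a theorem of Mazurowski--Wang--Yao \cite{MWY}.

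A closed oriented manifold $B^p$ is \emph{enlargeable} if for every $\varepsilon>0$ some covering of $B$ has an $\varepsilon$-Lipschitz map to $\mathbb S^p$ which is constant outside a compact set and has nonzero degree \cite{GL}. No spin condition is imposed. Tori and all closed oriented manifolds of nonpositive sectional curvature are enlargeable.

\begin{theorem}\label{thm:enl}
Assume \eqref{range}. Let $N^n$ be complete, connected and oriented, with nonnegative spectral $(\gamma,m)$-intermediate curvature. Suppose that there is a smooth proper map
\[
f:N\to B^m\qquad\text{or}\qquad f:N\to B^{m-1}\times\R\quad(m\ge2),
\]
with $B$ enlargeable, whose regular fibers are nonzero in $H_{n-m}(N;\R)$. Then $\Ric_N\ge0$ and $\widetilde N$ is isometric to $E\times\R^j$, with $E$ closed and $j\ge m$.
\end{theorem}

This contains Theorem \ref{thm:CH} for $m\ge2$, together with a spectral version for an explicit range of $\gamma$. It also shows that if $B^m$ is closed and hyperbolic, then $M^{n-m}\times B^m$ has no metric with $C_m\ge0$.

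Our second result extends the cylinder theorem of Chodosh--Eichmair--Moraru \cite{CEM} from scalar curvature in dimension three to bi-Ricci curvature. For smooth $u$ it answers the question posed in \cite[Remark 3.5]{CH}. An oriented hypersurface is \emph{absolutely minimizing} for $\int u^\gamma$ if each of its compact domains has least weighted mass among compactly supported integral currents with the same boundary.

\begin{theorem}\label{thm:cyl}
Let $3\le n\le5$ and $0\le\gamma<6-n$. Let $N^n$ be complete, connected and orientable, with $-\gamma\Delta u+C_2u\ge0$ for a smooth $u>0$. Suppose that $N$ contains a connected, properly embedded, oriented hypersurface which is absolutely minimizing for $\int u^\gamma$ and has at least two ends. Then $N$ is isometrically covered by $E\times\R^2$, where $E$ is closed and $\Ric_E\ge0$.
\end{theorem}

The statement fails for every $n\ge6$, already for $\gamma=0$ (Remark \ref{rem:sharp}).

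\subsection{Idea of proof}
The recursion theorem of \cite{CH} passes spectral intermediate curvature from a manifold to its weighted minimizers. Without a torus we have no control of the topology of these minimizers, so we argue by induction on a statement about pointed limits (Proposition \ref{prop:key}). It says that in a sequence of manifolds which are not thin, and whose curvature is almost nonnegative everywhere and positive off an exceptional set, some limit based in the exceptional set is rigid.

For the inductive step we consider \emph{flat walls}, the totally geodesic hypersurfaces that appear in the equality case of the recursion. If each point of a limit lies on a flat wall, that limit has nonnegative Ricci curvature. Flat walls may cross one another, so this step needs a Liouville theorem for Jacobi fields that change sign (Lemma \ref{lem:liouville}). Otherwise, a small change of the weight moves the exceptional set into a region that no flat wall meets. A $\mu$-bubble for the new weight then contradicts the induction hypothesis.

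For Theorem \ref{thm:cyl} we show that each minimizing cylinder is a one-sided limit of others. It follows that the set of their unit normals is invariant under the geodesic flow, which gives the product structure.

\subsection{A comparison with earlier proofs}
The arguments of \cite{CKL,Xu} foliate a neighborhood of a closed slice, and those of \cite{CH} split a chain of cylinders. The slices in our induction converge to noncompact manifolds of unknown topology. The device of making the curvature positive outside a small ball, so as to draw a minimizer into it, is due to Liu \cite{Liu} and builds on a deformation of Ehrlich \cite{Eh}. It is used in \cite{CEM}, and for weights in \cite{CH}. The exclusion of caps in Lemma \ref{lem:neck} adapts an argument of \cite{CEM}. The $\mu$-bubbles are Gromov's \cite{Gr}, and in the noncompact case we choose them as in \cite{CL,Zhu}.

\subsection{Final remark}
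Several questions remain open. Xu \cite{Xu} asked whether uniformly positive $C_m$ bounds the Urysohn $(m-1)$-width; see \cite{OAI} for $m=n-1$. Alternative (ii) concerns inductive dimension, and we do not obtain a width bound from it when $m\ge3$. Among the pairs with $n\le7$ that \eqref{range} excludes, Theorem \ref{thm:main} is false for $(7,3)$ and $(7,4)$ by the examples of \cite{Xu}, and we do not decide $(6,2)$, $(6,3)$ or $(7,2)$. We prove Theorem \ref{thm:cyl} only for $m=2$.

\medskip
Section \ref{sec:red} contains the recursion inequality, and Section \ref{sec:walls} treats flat walls. Theorems \ref{thm:main} and \ref{thm:enl} and Corollary \ref{cor:main} are proved in Section \ref{sec:split}, and Theorem \ref{thm:cyl} in Section \ref{sec:cyl}.

\section{Reduction of spectral intermediate curvatures}\label{sec:red}

Fix $\ell=n-m$, and let $X$ have dimension $\ell+j$ with $0\le j\le m$. For a tangent $\ell$-plane $W$ with orthonormal basis $\{e_a\}$, put
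\[
C^X(W)=\tfrac12\Big(\operatorname{Scal}_X-\sum_{a,b}R(e_a,e_b,e_a,e_b)\Big).
\]
Then $C_j=\min_WC^X(W)$, and $C_0=0$. For a smooth function $\psi$, which we call a \emph{weight}, and $\gamma>0$, define
\[
\mC_\gamma(\psi)=C_j-\Delta\psi-\gamma^{-1}|\nabla\psi|^2 .
\]
With $\psi=\gamma\log u$, the spectral condition reads $\mC_\gamma(\psi)\ge0$. If $\gamma=0$, we take $\psi=0$ and replace $\gamma$ by a small positive number. So we assume $\gamma>0$ from now on.

Put
\[
b_j=2j-\ell(j-1),\qquad \Gamma_j=\frac{2b_j}{b_{j-1}}\quad(j\ge1),\qquad\Gamma_0=\infty .
\]
The $b_j$ form an arithmetic progression from $b_0=\ell$ to $b_m=m^2-mn+m+n$, so they are all positive. The last condition in \eqref{range} is $\gamma<\Gamma_m$. Moreover $\Gamma_1=4/\ell$, and for $j\ge2$ we have $\Gamma_j<4$ and $4/(4-\Gamma_j)=\Gamma_{j-1}$. Hence, whenever $j\ge1$ and $0<\gamma<\Gamma_j$, we can and do fix $\gamma'$ with
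\[
\frac4{4-\gamma}<\gamma'<\Gamma_{j-1}.
\]

Let $h$ be smooth on an open subset of $X$. A \emph{$\mu$-bubble} is the boundary of a set $\Omega$ that minimizes $\int_{\partial\Omega}e^\psi-\int_\Omega he^\psi$ under changes compactly supported in the domain of $h$. Since $\dim X\le7$, we have the following standard facts \cite{Gr,CL,Zhu,Simon}.

\begin{enumerate}
\item[(F1)] Let $s_-<s_+$ be regular values of a smooth proper function $\rho$. If $h$ is smooth on $\{s_-<\rho<s_+\}$ and $h\to\pm\infty$ as $\rho\to s_\mp$, then there is a set $\Omega$ with $\{\rho\le s_-\}\subset\Omega\subset\{\rho<s_+\}$ whose boundary is a smooth closed $\mu$-bubble, possibly empty.
\item[(F2)] The second fundamental form of a $\mu$-bubble and its derivatives satisfy interior bounds, in terms of bounds for the injectivity radius and for the curvature, $d\psi$, $h$ and their derivatives. If these data converge smoothly, then minimizers subconverge to a minimizer, and their boundaries converge smoothly with multiplicity one.
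\end{enumerate}

Let $\Sigma$ be a complete component of a $\mu$-bubble, with outer normal $\nu$, second fundamental form $A=\nabla\nu$ and mean curvature $H$. Then $H+\psi_\nu=h$. By stability there are a smooth function $w$ on $\Sigma$ and a number $\lambda\ge0$ with
\begin{equation}\label{jacobi}
-\Delta_\Sigma w-|\nabla^\Sigma w|^2-\langle\nabla^\Sigma\psi,\nabla^\Sigma w\rangle=|A|^2+\Ric(\nu,\nu)-\nabla^2\psi(\nu,\nu)+h_\nu+\lambda .
\end{equation}
If $\Sigma$ is closed, $e^w$ is the first eigenfunction of the stability operator and $\lambda$ is its eigenvalue. Otherwise we use \cite{FCS} and take $\lambda=0$. We always give $\Sigma$ the weight $\psi'=\psi+w$.

The next statement is the recursion theorem \cite[Theorem 2.7]{CH}, in a form that allows $h\ne0$ and retains the terms needed for rigidity.

\begin{theorem}\label{thm:rec}
Let $j\ge1$ and $0<\gamma<\Gamma_j$. There is $c=c(\ell,j,\gamma,\gamma')>0$ such that, on $\Sigma$,
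\begin{equation}\label{rec}
\mC_{\gamma'}(\psi')\ge\mC_\gamma(\psi)+\lambda-|\nabla h|+c\big(h^2+|A|^2+|\nabla\psi|^2+|\nabla^\Sigma w|^2\big).
\end{equation}
\end{theorem}

\begin{proof}
Fix an $\ell$-plane $W\subset T\Sigma$, and write $x=\tr_WA$, $y=H-x$, $z=\psi_\nu$, $\xi=\nabla^\Sigma\psi$ and $\zeta=\nabla^\Sigma w$. The Gauss equation gives
\[
C^\Sigma(W)=C^X(W)-\Ric(\nu,\nu)+\tfrac12\big(H^2-|A|^2-x^2+|A|_W|^2\big).
\]
Also $\Delta_\Sigma\psi=\Delta\psi-\nabla^2\psi(\nu,\nu)-Hz$. Combining these with \eqref{jacobi},
\[
C^\Sigma(W)-\Delta_\Sigma\psi'-\frac{|\nabla^\Sigma\psi'|^2}{\gamma'}\ge\mC_\gamma(\psi)+\lambda+h_\nu+Q_1+Q_2,
\]
where
\begin{align*}
2Q_1&=H^2-x^2+|A|^2+|A|_W|^2+2Hz+\tfrac2\gamma z^2,\\
Q_2&=\tfrac1\gamma|\xi|^2+\langle\xi,\zeta\rangle+|\zeta|^2-\tfrac1{\gamma'}|\xi+\zeta|^2 .
\end{align*}
The form $Q_2$ is positive definite because $1/\gamma'<1-\gamma/4$.

Suppose $j\ge2$. Then $|A|^2+|A|_W|^2$ is $2x^2/\ell+y^2/(j-1)$ plus a positive definite form in the remaining components of $A$. The part of $2Q_1$ in $x,y,z$ is therefore
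\[
\tfrac2\ell x^2+2xy+\tfrac j{j-1}y^2+2(x+y)z+\tfrac2\gamma z^2 .
\]
Its $(x,y)$-block has determinant $b_j/(\ell(j-1))>0$, and its minimum over $x,y$ is $(2/\gamma-b_{j-1}/b_j)z^2$. If $j=1$, then $y=0$ and the same formula for the minimum holds. So $Q_1$ is positive definite in $(A,z)$. Since $h=H+z$, minimizing over $W$ gives \eqref{rec}.
\end{proof}

\section{Flat walls}\label{sec:walls}

For a unit vector $\nu$, let $K_\nu(Y,Y)=R(Y,\nu,Y,\nu)$, a symmetric form on $\nu^\perp$. Let $(X,\psi)$ be complete and connected, of dimension $\ell+j$.

\begin{definition}\label{def:wall}
We call $(X,\psi)$ \emph{rigid} if $\psi$ is constant, $C_j\equiv0$, and, when $j\ge1$, $\Ric\ge0$.

For $j\ge1$, a \emph{flat wall} is a complete connected two-sided immersed hypersurface along which
\begin{enumerate}
\item[(a)] $A=0$, $\nabla\psi=0$, $\mC_\gamma(\psi)=0$ and $\Ric(\nu,\nu)=\nabla^2\psi(\nu,\nu)$;
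\item[(b)] if $j\ge2$, then $\Ric-K_\nu\ge0$ on $\nu^\perp$.
\end{enumerate}
An \emph{$\varepsilon$-wall through $y$} is an immersed hypersurface whose closed intrinsic ball of radius $1/\varepsilon$ about $y$ is compact and satisfies (a) and (b) up to errors at most $\varepsilon$.
\end{definition}

By the Gauss equation, (b) says that a flat wall has nonnegative Ricci curvature. We will use the following consequence of the compactness of immersions with bounded second fundamental form:
\begin{equation}\label{closed}
\parbox{0.85\textwidth}{if $(X_i,\psi_i,y_i)\to(X,\psi,y)$ smoothly and there are $\varepsilon_i$-walls through $y_i$ with $\varepsilon_i\to0$, then a subsequence of these converges to a flat wall through $y$.}
\end{equation}
Indeed, the local graphs converge in $C^1$ to a totally geodesic hypersurface, and the other conditions involve only the point and the normal.

\begin{lemma}\label{lem:field}
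Let $\Sigma$ be a complete connected two-sided totally geodesic immersed hypersurface and $p\in\Sigma$. Let $f_i$ be functions on an exhaustion of $\Sigma$, tending to zero in $C^1_{\rm loc}$, whose normal graphs are totally geodesic. If $\theta_i=|f_i(p)|+|\nabla f_i(p)|>0$, then $f_i/\theta_i$ subconverges in $C^1_{\rm loc}$ to a function $f\not\equiv0$ with
\begin{equation}\label{hess}
\nabla^2f=-fK_\nu .
\end{equation}
\end{lemma}

\begin{proof}
In Fermi coordinates, the vanishing of the second fundamental form of the graph reads $\nabla^2f_i=-f_iK_\nu+O(f_i^2+|\nabla f_i|^2)$ on compact sets. Gronwall's inequality along paths from $p$ bounds $f_i/\theta_i$ in $C^2_{\rm loc}$, and we pass to the limit.
\end{proof}

The next lemma handles solutions that change sign. Its proof is modelled on the gradient bound for global solutions of the one-phase free boundary problem (see \cite{CJK}).

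\begin{lemma}\label{lem:liouville}
Let $\Sigma^d$, $d\ge2$, be complete and connected with $\Ric\ge0$. Let $K$ be a smooth trace-free symmetric $2$-tensor. If $\nabla^2f=-fK$ has a solution $f\not\equiv0$, then $K=0$.
\end{lemma}

\begin{proof}
The function $f$ is harmonic. If it has no zeros, it is constant by the gradient estimate \cite{CY}, and $K=0$. Suppose that it has zeros. The equation is a linear ODE along geodesics, so $\nabla f\ne0$ on $\{f=0\}$. As $\nabla^2f=0$ there, $\{f=0\}$ is a properly embedded totally geodesic hypersurface on which $|\nabla f|$ is locally constant. Let $U$ be a component of $\{f\neq0\}$; we may assume $f>0$ on $U$. It suffices to show $\nabla^2f=0$ on $U$.

\medskip
\textbf{Claim 1:} $\partial U$ has at most two components.

Reflect $\overline U$ repeatedly in all boundary components. This produces a complete manifold with a $C^2$ metric of nonnegative Ricci curvature, on which a free product of copies of $\Z_2$, one for each component, acts isometrically and permutes the copies of $U$ freely. By volume comparison its finitely generated subgroups have polynomial growth \cite{Milnor}. Since $\Z_2*\Z_2*\Z_2$ grows exponentially, the claim follows.

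\medskip
So $\kappa=\max_{\partial U}|\nabla f|$ exists. Let $r$ be the distance to $\partial U$, which is superharmonic on $U$ because $\Ric\ge0$ and $\partial U$ is minimal.

\medskip
\textbf{Claim 2:} $f\le\kappa r$.

By Laplacian comparison, $d(x,\cdot)^{-d}$ is subharmonic away from $x$. Let $x\in U$ and $0<\eta<1$, and suppose that $f\ge\sigma$ on the sphere of radius $(1-\eta)r(x)$ about $x$. Compare $f$ with a multiple of $d(x,\cdot)^{-d}-r(x)^{-d}$ on the annulus between this sphere and the one of radius $r(x)$. Differentiating at a nearest boundary point gives
\begin{equation}\label{hopf}
\kappa\ge\frac{\sigma}{r(x)}\cdot\frac{d}{(1-\eta)^{-d}-1}.
\end{equation}
Take $\eta=1/2$ and use the Harnack inequality \cite{CY}. We find that $\Lambda=\sup f/r$ is finite. The gradient estimate then gives $|\nabla f|\le C(d)\Lambda$.

The function $v=\Lambda r-f$ is nonnegative, superharmonic and has bounded gradient. Choose $x_i$ with $v(x_i)/r_i\to0$, where $r_i=r(x_i)$. For fixed $\eta$ we assert that
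\[
\sup\{v(z):d(z,x_i)\le(1-\eta)r_i\}=o(r_i).
\]
Suppose that $v(z)\ge\epsilon r_i$ at such a point $z$. Then $v\ge\epsilon r_i/2$ on a ball about $z$ whose radius is a fixed multiple of $r_i$. Comparison with the radial subharmonic function on $B_{\eta r_i}(z)\subset U$ gives $v\ge\epsilon'r_i$ on $B_{\eta r_i/2}(z)$, with $\epsilon'>0$ independent of $i$. Repeating this at most $2/\eta+1$ times along a segment from $z$ to $x_i$ bounds $v(x_i)/r_i$ from below. This proves the assertion.

Since $r\ge\eta r_i$ on the sphere of radius $(1-\eta)r_i$ about $x_i$, we can use $\sigma=\Lambda\eta r_i-o(r_i)$ in \eqref{hopf}. Letting $i\to\infty$ and then $\eta\to0$ gives $\kappa\ge\Lambda$.

\medskip
Now $\kappa r-f\ge0$ is superharmonic, and it vanishes together with its normal derivative on a component of $\partial U$. By Hopf's lemma and the strong maximum principle, $f=\kappa r$. So $|\nabla f|$ is constant on $U$, and Bochner's formula gives $\nabla^2f=0$.
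\end{proof}

\begin{proposition}\label{prop:covered}
Let $j\ge1$. If each point of $(X,\psi)$ lies on a flat wall, then $(X,\psi)$ is rigid.
\end{proposition}

\begin{proof}
By (a), $\psi$ is constant, $C_j\equiv0$, and $\Ric(\nu,\nu)=0$ along each flat wall. For $j=1$ there is nothing more to prove, so let $j\ge2$. By \eqref{closed}, the set $\mathcal N$ of unit normals of flat walls is closed in the unit tangent bundle.

Fix $p\in X$. For $\nu\in\mathcal N\cap T_pX$, let $D_\nu$ be the exponential image of a small disk in $\nu^\perp$. Suppose that each such $\nu$ had a neighborhood in $\mathcal N$ consisting only of normals to $D_\nu$. Then $\mathcal N\cap T_pX$ would be finite. As $\mathcal N$ is closed and projects onto $X$, finitely many disks $D_\nu$ would cover a neighborhood of $p$, which is impossible. So some $\nu\in\mathcal N\cap T_pX$ is a limit of vectors $\nu_i\in\mathcal N$ that are not normal to $D_\nu$.

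Let $\Sigma$ be the universal cover of the flat wall with normal $\nu$. The flat wall with normal $\nu_i$ can be continued as a small normal graph along every path of bounded length in $\Sigma$, once $i$ is large. Since $\Sigma$ is simply connected, these graphs are single-valued over any compact set for large $i$. They do not vanish identically near $p$, so $\theta_i>0$ by ODE uniqueness. Lemma \ref{lem:field} gives a nontrivial solution of \eqref{hess}. As $\tr K_\nu=\Ric(\nu,\nu)=0$ and $\Ric_\Sigma\ge0$, Lemma \ref{lem:liouville} shows that $K_\nu=0$. Thus $\Ric\ge0$ on $\nu^\perp$ by (b). Finally $\Ric(\nu,\cdot)=0$, by (a) and the Codazzi equation. So $\Ric\ge0$ at $p$.
\end{proof}

We end this section with the perturbation of the weight. Let $\mL=\Delta+\frac2\gamma\langle\nabla\psi,\nabla\cdot\rangle$. If $\phi\ge0$ is smooth and $t\phi<1$, then writing $\mC_\gamma(\psi)=C_j-\gamma\Delta u/u$ with $u=e^{\psi/\gamma}$ shows that
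\begin{equation}\label{pert}
\mC_\gamma\big(\psi+\gamma\log(1-t\phi)\big)=\mC_\gamma(\psi)+\frac{\gamma t\,\mL\phi}{1-t\phi}.
\end{equation}

\begin{lemma}\label{lem:barrier}
Let $Y\subset X$ and $D\ge1$. Suppose that on $N_{D+1}(Y)$ the injectivity radius is bounded below and the curvature, $d\psi$ and their derivatives are bounded. For every sufficiently small $\delta>0$ there is a smooth $\phi\ge0$, supported in $N_{D+1}(Y)$, such that
\[
\mL\phi\ge0\ \text{ off }N_\delta(Y),\qquad \mL\phi\ge1\ \text{ on }N_D(Y)\setminus N_\delta(Y).
\]
The threshold for $\delta$ depends only on the given bounds. The $C^k$ norms of $\phi$ depend only on these bounds, $k$, $D$ and $\delta$.
\end{lemma}

\begin{proof}
We may assume that $Y$ is closed and that $5\delta$ is less than $1$ and less than the injectivity radius. Let $\varphi(s)$ be smooth, constant near $0$, positive for $s<4\delta$, zero for $s\ge4\delta$, and equal to $e^{-\Lambda/(4\delta-s)}$ on $[\delta/2,4\delta)$. On this interval $\varphi''/|\varphi'|$ is as large as we wish when $\Lambda$ is large. So we can arrange that
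\begin{equation}\label{bump}
\mL\big(\varphi(d(z,\cdot))\big)>0\quad\text{on }B_{4\delta}(z)\setminus B_\delta(z),
\end{equation}
with a uniform positive lower bound on $\overline B_{3\delta}(z)\setminus B_\delta(z)$, for all $z\in N_D(Y)$.

Let $k_0\ge0$ be the least integer with $(k_0+2)\delta\ge D$. For $0\le k\le k_0$, let $\phi_k$ be the sum of the functions $\varphi(d(z,\cdot))$ over a maximal $\delta$-separated subset of $N_{k\delta}(Y)$. The supports have bounded overlap. Thus $|\mL\phi_k|\le C$ everywhere, $\mL\phi_k\ge0$ off $N_{(k+1)\delta}(Y)$, and $\mL\phi_k\ge1/C$ on $N_{(k+2)\delta}(Y)\setminus N_{(k+1)\delta}(Y)$. Take $\phi=\sum a_k\phi_k$, where $a_k=C(1+C\sum_{i>k}a_i)$.
\end{proof}

\section{Splitting theorems}\label{sec:split}

\subsection{Rigid limits}
Let $(X_i,\psi_i)$ be complete connected weighted manifolds of the same dimension, and let $B_i\subset X_i$. We say that the sequence has \emph{bounded geometry near $B_i$} if for all $r$ and $k$ there is $\Lambda$ with the following property: for all large $i$, on $N_r(B_i)$, the injectivity radius is at least $1/\Lambda$, and the curvature, $d\psi_i$ and their first $k$ derivatives are bounded by $\Lambda$. For any $x_i\in B_i$, a subsequence of $(X_i,\psi_i-\psi_i(x_i),x_i)$ then converges smoothly. We call the result a \emph{limit based in $B_i$}.

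\begin{lemma}\label{lem:descent}
Let $j\ge1$ and $0<\gamma<\Gamma_j$. Suppose that $(X_i^{\ell+j},\psi_i)$ has bounded geometry near $B_i$ and that $\mC_\gamma(\psi_i)\ge-o(1)$. Let $\Sigma_i$ be a connected covering of a closed component of a $\mu$-bubble in $X_i$ with function $h_i$, and give it the lifted weight $\psi_i'$. Let $B_i'\subset\Sigma_i$ lie over $B_i$. Suppose that for each $r$, the function $h_i$ is eventually defined on the $r$-neighborhood in $X_i$ of the image of $B_i'$, and tends to zero there uniformly with all derivatives.

Then $(\Sigma_i,\psi_i')$ has bounded geometry near $B_i'$. If it converges to a rigid limit with base points $x_i\in B_i'$, then for each $\varepsilon>0$ the hypersurface $\Sigma_i$ is an $\varepsilon$-wall through $x_i$ for all large $i$.
\end{lemma}

\begin{proof}
By (F2), the metrics of $\Sigma_i$ and the coefficients of the stability operator satisfy the required bounds near $B_i'$. If $B_i'\ne\emptyset$, a test function supported in a small ball bounds the eigenvalue $\lambda_i$. The Harnack inequality and Schauder estimates then bound the derivatives of $w_i$ near $B_i'$.

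If the limit is rigid, then $\mC_{\gamma'}(\psi_i')\to0$ uniformly on intrinsic balls of any fixed radius about $x_i$. By \eqref{rec}, the quantities $\lambda_i$, $A$, $\nabla\psi_i$, $\nabla^{\Sigma_i} w_i$ and $\mC_\gamma(\psi_i)$ all tend to zero there. By interpolation so does the Hessian of $w_i$. Now \eqref{jacobi} gives $\Ric(\nu,\nu)-\nabla^2\psi_i(\nu,\nu)\to0$. If $j\ge2$, the limit has nonnegative Ricci curvature, and the Gauss equation gives (b) up to an error $o(1)$.
\end{proof}

\begin{proposition}\label{prop:key}
Let $0\le j\le m$ and $0<\gamma<\Gamma_j$. Let $(X_i^{\ell+j},\psi_i)$ have bounded geometry near $B_i$, and let $X_i$ be closed if $j=0$. Suppose that there are positive numbers $\tau_i\to0$ and $L_i$, with $\tau_iL_i^2\to\infty$, such that
\begin{enumerate}
\item $X_i$ is not $(j-1,L_i)$-thin;
\item $\mC_\gamma(\psi_i)\ge-o(1)$ on $X_i$, and $\mC_\gamma(\psi_i)\ge\tau_i$ on $X_i\setminus B_i$.
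\end{enumerate}
Then some limit based in $B_i$ is rigid.
\end{proposition}

\begin{proof}
We use induction on $j$. If $j=0$, let $x_i$ be a minimum point of $\psi_i$. Then $\mC_\gamma(\psi_i)\le0$ at $x_i$, so $x_i\in B_i$. In the limit we obtain a superharmonic function that attains its minimum, and it is constant.

Let $j\ge1$, and suppose that no limit based in $B_i$ is rigid. Call $y\in X_i$ \emph{$D$-free} if there is no $(1/D)$-wall through any point of $B_{1/D}(y)$.

\medskip
\textbf{Step 1:} There is $D\ge1$ such that, for all large $i$, each point of $B_i$ is within distance $D$ of a $D$-free point.

Otherwise, along a subsequence, there are $D_i\to\infty$ and $x_i\in B_i$ with no $D_i$-free point within distance $D_i$. By \eqref{closed}, each point of a limit based at $x_i$ lies on a flat wall. This limit is rigid by Proposition \ref{prop:covered}, contrary to our assumption.

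\medskip
\textbf{Step 2:} We move the exceptional set.

Let $Y_i$ be the set of $D$-free points in $N_D(B_i)$, so that $B_i\subset N_D(Y_i)$. Apply Lemma \ref{lem:barrier} to $Y_i$, with a fixed $\delta<1/D$, to obtain functions $\phi_i$ whose $C^k$ norms stay bounded. Choose $\epsilon_i\to0$ with $\mC_\gamma(\psi_i)\ge-\epsilon_i$, $\epsilon_i\ge0$, and put
\[
t_i=\frac{\epsilon_i+\tau_i}\gamma,\qquad\hat\psi_i=\psi_i+\gamma\log(1-t_i\phi_i),\qquad\hat B_i=N_\delta(Y_i).
\]
Then $\hat\psi_i-\psi_i\to0$ with all derivatives, and $(X_i,\hat\psi_i)$ has bounded geometry near $\hat B_i$. By \eqref{pert} there are positive numbers $\hat\epsilon_i\to0$ such that
\[
\mC_\gamma(\hat\psi_i)\ge-\hat\epsilon_i\ \text{ on }X_i,\qquad \mC_\gamma(\hat\psi_i)\ge\tau_i\ \text{ on }X_i\setminus\hat B_i .
\]

\medskip
\textbf{Step 3:} We pass to a $\mu$-bubble.

By (1) there is a nonempty compact $K_i\subset X_i$ such that no compact smooth domain between $K_i$ and $N_{L_i}(K_i)$ has $(j-2,L_i)$-thin boundary. Choose a smooth function $\rho_i$ with $|\rho_i-d(K_i,\cdot)|<1$ and $|\nabla\rho_i|\le2$. We construct it by Riemannian convolution and a partition of unity adapted to the distance from $\hat B_i$. On each $N_r(\hat B_i)$ the smoothing radius can be taken independent of $i$ for large $i$, so the higher derivatives of $\rho_i$ are uniformly bounded there.

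Pick regular values $s_-\in(1,2)$ and $s_+\in(L_i-2,L_i-1)$, and let $l_i=s_+-s_-$. With $c$ from Theorem \ref{thm:rec}, put
\[
h_i=\frac{4\pi}{c\,l_i}\cot\frac{\pi(\rho_i-s_-)}{l_i}.
\]
As a function of $\rho_i$, this satisfies
\begin{equation}\label{riccati}
-h_i'=\frac c4h_i^2+\frac{4\pi^2}{c\,l_i^2}.
\end{equation}
So $|\nabla h_i|\le\frac c2h_i^2+\frac12\tau_i$ for large $i$. Apply (F1) with the weight $\hat\psi_i$. By the choice of $K_i$, some component $\Sigma_i$ of the resulting $\mu$-bubble is not $(j-2,L_i)$-thin. By \eqref{rec}, its weight $\psi_i'=\hat\psi_i+w_i$ satisfies
\[
\mC_{\gamma'}(\psi_i')\ge\mC_\gamma(\hat\psi_i)+\tfrac c2h_i^2-\tfrac12\tau_i .
\]
Let
\[
B_i'=\Sigma_i\cap\hat B_i\cap\{\tfrac c2h_i^2\le\hat\epsilon_i+\tau_i\}.
\]
Then $\mC_{\gamma'}(\psi_i')\ge-o(1)$ on $\Sigma_i$, and $\mC_{\gamma'}(\psi_i')\ge\tau_i/2$ off $B_i'$. By \eqref{riccati}, $h_i$ tends to zero with all derivatives on each $N_r(B_i')$. So Lemma \ref{lem:descent} applies, and $(\Sigma_i,\psi_i')$ has bounded geometry near $B_i'$.

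By the induction hypothesis, a subsequence has a rigid limit based at points $x_i\in B_i'$. By Lemma \ref{lem:descent}, and since $\hat\psi_i-\psi_i\to0$, the hypersurface $\Sigma_i$ is a $(1/D)$-wall through $x_i$ in $(X_i,\psi_i)$ for large $i$. But $x_i$ is at distance less than $1/D$ from a $D$-free point. This is a contradiction.
\end{proof}

\subsection{Closed manifolds}
We need three facts about thinness.

\begin{lemma}\label{lem:thin}
\begin{enumerate}
\item Let $X$ be complete and oriented, and let $F:X\to\mathbb S^p$, $p\ge1$, be smooth, $\varepsilon$-Lipschitz, and equal to the south pole outside a compact set. Let $\alpha$ be a $p$-form of integral one supported near the north pole. Suppose that $\int_XF^*\alpha\wedge\omega\ne0$ for some closed form $\omega$. If $2^p\varepsilon L<1$, then $X$ is not $(p-1,L)$-thin.
\item Let $S$ be closed and oriented and $B^p$ enlargeable, with volume form $\beta$. Suppose that $\int_Sf^*\beta\wedge\omega\ne0$ for some smooth $f:S\to B$ and closed form $\omega$. Then for every $L$, some connected covering of a component of $S$ is not $(p-1,L)$-thin.
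\item If $E$ is closed and connected, then every manifold isometrically covered by $E\times\R^j$ is $(j,1+\diam E)$-thin.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose that $X$ is $(p-1,L)$-thin. If $p=1$, then $F$ is null-homotopic on each component, each of which is closed. So the integral vanishes. If $p>1$, let $K$ be the preimage of the closed northern hemisphere, and take $\Omega$ from Definition \ref{def:thin}. Then $F(\partial\Omega)$ lies within $\varepsilon L$ of the equator. Projecting to the equator gives a $2\varepsilon$-Lipschitz map $F':\partial\Omega\to\mathbb S^{p-1}$. Away from the south pole, $\alpha$ has a primitive that equals, near the equator, the pullback of a form $\alpha'$ of integral one on $\mathbb S^{p-1}$. By Stokes' theorem, $\int_{\partial\Omega}F'^*\alpha'\wedge\omega\ne0$. Since $\partial\Omega$ is closed, only the cohomology class of $\alpha'$ matters, and we conclude by induction on $p$.

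(2) Pull back to $S$ a covering of $B$ with a sufficiently contracting map of nonzero degree to $\mathbb S^p$. The integral in (1) is a nonzero multiple of $\int_Sf^*\beta\wedge\omega$, so (1) applies to some component.

(3) Isometries of $E\times\R^j$ preserve the product structure. We prove the statement for each quotient $(E\times Y)/G$, where $Y^j$ is complete and $G$ acts freely and properly by product isometries. For $j=0$ the components are quotients of $E$. Let $j>0$ and let $K$ be compact. Project the preimage of $K$ to $Y$. Since $G$ acts properly on $Y$, there is a smooth invariant function $\chi$ equal to $1$ on this projection and supported in its $1$-neighborhood. For a regular value $s\in(0,1)$, take $\Omega=(E\times\{\chi\ge s\})/G$. Its boundary is $(E\times\chi^{-1}(s))/G$, and induction applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that (ii) fails. Choose connected coverings $X_i$ of $N$ that are not $(m-1,i)$-thin, with the lifted weights. Proposition \ref{prop:key} applies with $j=m$, $B_i=X_i$, $L_i=i$ and $\tau_i=1/i$, and gives a rigid limit. A ball of radius $\diam N$ in $X_i$ maps onto $N$, so $\Ric_N\ge0$. By \cite{CG}, $\widetilde N=E\times\R^j$ with $E$ closed. By Lemma \ref{lem:thin}(3) we have $j\ge m$.

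Conversely, if (i) holds, apply Lemma \ref{lem:thin}(1) to a contracting map $\R^j\to\mathbb S^j$ of degree one, with $\omega$ the volume form of $E$. It shows that $\widetilde N$ is not $(j-1,L)$-thin, hence not $(m-1,L)$-thin, for any $L$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Suppose that $\widetilde N$ is $(m-1,L)$-thin.

(1) Let $z$ be the midpoint of a minimizing segment from $x$ to $y$ in $\widetilde N$, with $r=d(x,z)>L$. Take $\Omega$ for $K=\overline B_r(x)$. Since $\partial\Omega$ separates $x$ from $y$ and $\widetilde N$ is simply connected, a single component $S$ of $\partial\Omega$ separates them. It has diameter at most $L$, and it meets the segment within distance $L$ of $z$. So every path from $x$ to $y$ passes within $2L$ of $z$, as is trivially true when $r\le L$. By Manning's criterion \cite[Theorem 4.6]{Man}, $\widetilde N$ is quasi-isometric to a tree. Hence $\pi_1(N)$ is virtually free \cite[Chapter 20]{DK}.

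(2) We use the linking argument of \cite{CL,MWY} to reach a contradiction. Since $\widetilde N$ is noncompact, it contains a line $\sigma$. As $H_{n-1}(\widetilde N;\Z)=0$, every compact $(n-1)$-cycle has intersection number zero with $\sigma$. For large $R$, take $\Omega$ for $K=\overline B_{10R}(\sigma(0))$. Then $S=\partial\Omega$ has intersection number $\pm1$ with $\sigma([0,\infty))$, and it meets $\sigma$ only at points $\sigma(s)$ with $10R\le|s|\le10R+L$. If $m=2$, the components of $S$ that meet the positive ray already form a cycle with intersection number $\pm1$.

Let $m=3$. By cocompactness and $H_{n-2}(\widetilde N;\Z)=0$, there is $R_0$ such that each $(n-2)$-cycle of diameter at most $L$ bounds in its $R_0$-neighborhood (see \cite{MWY}). Take $R>2(R_0+L)$. Since $S$ is $(1,L)$-thin, we can choose $\Omega'\subset S$ for the compact set $S\cap\overline B_R(\sigma(10R))$. The points of $\partial\Omega'$ are at distance between $10R$ and $10R+L$ from $\sigma(0)$, and between $R$ and $R+L$ from $\sigma(10R)$. By the triangle inequality they are farther than $R_0$ from $\sigma$. Filling the components of $\partial\Omega'$ therefore closes $\Omega'$ to a cycle with intersection number $\pm1$ with $\sigma$.
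\end{proof}

\subsection{Maps to enlargeable manifolds}

\begin{proof}[Proof of Theorem \ref{thm:enl}]
Choose a closed form $\omega$ on $N$ whose integral over a regular fiber is nonzero, and a volume form $\beta$ on $B$. If the target is $B^m$, then $N$ is closed, and Lemma \ref{lem:thin}(2) rules out alternative (ii) of Theorem \ref{thm:main}.

Now let $f=(f_1,f_2):N\to B^{m-1}\times\R$. We may assume that $0$ is a regular value of $f_2$. Put $S_0=f_2^{-1}(0)$. Then
\begin{equation}\label{class}
\int_{S}f_1^*\beta\wedge\omega\ne0\quad\text{for every closed }S\text{ homologous to }S_0 .
\end{equation}
The map $f$ is onto, so both sides of $S_0$ are unbounded. Let $\rho$ be a smooth function within $1$ of the signed distance to $S_0$, with $|\nabla\rho|\le2$.

Suppose that $(N,\psi)$ is not rigid. By Proposition \ref{prop:covered} and \eqref{closed}, there are $y\in N$ and $D$ such that $y$ is $D$-free. Apply Lemma \ref{lem:barrier} to $Y=\{y\}$, with $\delta<1/D$ and a radius so large that the neighborhood contains $\{|\rho|\le1\}$. Put $\psi_t=\psi+\gamma\log(1-t\phi)$ and $B_0=\overline B_\delta(y)$. For small $t>0$ we have $\mC_\gamma(\psi_t)\ge-Ct$ everywhere, $\mC_\gamma(\psi_t)\ge0$ off $B_0$, and $\mC_\gamma(\psi_t)\ge\gamma t$ on $\{|\rho|\le1\}\setminus B_0$.

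Let $\chi$ be a smooth odd function that vanishes near $0$ and equals $1$ on $[1,\infty)$. Choose $\eta\in(t^2,2t^2)$ such that $\pm4/(c\eta)$ are regular values of $\rho$, and set
\[
h_t=-\frac{\eta\,\chi(\rho)}{1-\frac c4\eta|\rho|}.
\]
Where $|\rho|\ge1$ we have $|h_t|\ge\eta$ and $|\nabla h_t|\le\frac c2h_t^2$. Where $|\rho|\le1$ we have $|\nabla h_t|\le C\eta$. Let $S_t$ be the $\mu$-bubble given by (F1) for $\psi_t$ and $h_t$. By \eqref{rec}, for small $t$ its weight satisfies $\mC_{\gamma'}\ge-Ct$ everywhere and $\mC_{\gamma'}\ge\frac c2t^4$ off $B_0$.

Since $S_t$ is homologous to $S_0$, \eqref{class} and Lemma \ref{lem:thin}(2) give a connected covering $\Sigma_t$ of a component of $S_t$ that is not $(m-2,t^{-4})$-thin. Let $B_t'\subset\Sigma_t$ be the preimage of $B_0$, and let $t\to0$ along a sequence. On compact sets, $h_t\to0$ and $\psi_t\to\psi$ smoothly. So Lemma \ref{lem:descent} applies, and Proposition \ref{prop:key} with $j=m-1$ gives a rigid limit based in $B_t'$. By Lemma \ref{lem:descent} again, there is a $(1/D)$-wall through a point of $B_0$. This contradicts the choice of $y$.

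Thus $\Ric_N\ge0$. As $N$ has two ends, \cite{CG} gives $N=N'\times\R$ with $N'$ closed, and $\widetilde{N'}=E\times\R^{j'}$ with $E$ closed. The class of $S_0$ is a multiple of that of $N'$, so the integral in \eqref{class} over $N'$ is nonzero. Parts (2) and (3) of Lemma \ref{lem:thin} give $j'\ge m-1$.
\end{proof}

\section{Minimizing cylinders}\label{sec:cyl}

In this section $m=2$, so that $\ell=n-2$ and $\Gamma_2=6-n$, and $(N,\psi)$ is as in Theorem \ref{thm:cyl}. All $\mu$-bubbles have $h=0$, and we call the corresponding sets \emph{minimizers}. We use the spectral splitting theorem of Antonelli--Pozzetta--Xu and Catino--Mari--Mastrolia--Roncoroni.

\begin{theorem}[\cite{APX,CMMR}]\label{thm:APX}
Let $S^d$, $d\ge2$, be complete with at least two ends. If $\lambda_1(-\gamma'\Delta+C_1)\ge0$ for some $0\le\gamma'<4/(d-1)$, then $S$ is isometric to $E\times\R$, with $E$ closed and $\Ric_E\ge0$.
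\end{theorem}

\begin{lemma}\label{lem:twoends}
Let $S$ be a connected covering of a component of the boundary of a minimizer for some weight $\hat\psi$. If $S$ has at least two ends and $\mC_\gamma(\hat\psi)\ge0$ along $S$, then $S$ is a flat wall for $\hat\psi$, isometric to $E\times\R$ with $E$ closed.
\end{lemma}

\begin{proof}
By \eqref{rec}, the weight $\psi'$ of $S$ has $\mC_{\gamma'}(\psi')\ge0$, and $\gamma'<\Gamma_1=4/(\dim S-1)$. So $S=E\times\R$ by Theorem \ref{thm:APX}. Then $C_1\equiv0$, and $e^{\psi'/\gamma'}$ is a positive superharmonic function on a parabolic manifold, hence constant. Thus $\mC_{\gamma'}(\psi')=0$, and \eqref{rec} and \eqref{jacobi} give (a) in Definition \ref{def:wall}. Condition (b) follows from $\Ric_S\ge0$.
\end{proof}

If the hypersurface in Theorem \ref{thm:cyl} does not separate, we pass to the infinite cyclic covering dual to it. A lift is still absolutely minimizing, because competitors project without increasing mass. So we may assume that it is the boundary of a set.

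Let $\mathbf M$ denote mass weighted by $e^\psi$. For a set $\Omega$ of locally finite perimeter, with boundary current $T$, define the \emph{excess}
\[
\mathbf e(\Omega)=\sup\big(\mathbf M(T\llcorner K)-\mathbf M((T+Z)\llcorner K)\big),
\]
where $K$ is compact and $Z$ is an integral $(n-1)$-cycle supported in $K$. So $\mathbf e(\Omega)=0$ means that $\partial\Omega$ is absolutely minimizing. The excess is lower semicontinuous under $L^1_{\rm loc}$ convergence, by the usual argument of gluing competitors along a generic slice. By a \emph{cylinder} we mean a component of the boundary of a set of zero excess which is a flat wall isometric to $E\times\R$, with $E$ closed. By Lemma \ref{lem:twoends}, the given hypersurface is a cylinder.

\begin{lemma}\label{lem:neck}
Let $\Sigma=E\times\R$ be a cylinder. Let $\Omega_i$ be minimizers for weights $\psi_i$, with $\mathbf e(\Omega_i)\le1$. Suppose that a component $S_i$ of $\partial\Omega_i$ contains normal graphs over an exhaustion of $\Sigma$ that tend to zero in $C^1_{\rm loc}$. Then the following holds for all large $i$: if $\mC_\gamma(\psi_i)\ge0$ along $S_i$, then $S_i$ is a flat wall for $\psi_i$, isometric to $E_i\times\R$ with $E_i$ closed.
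\end{lemma}

\begin{proof}
The weighted area of $S_i$ tends to infinity, as $\psi$ is constant on $\Sigma$. So $S_i$ is noncompact for large $i$, since otherwise deleting it would save more than $1$.

Let $F_i\subset S_i$ be the graph over $E\times\{0\}$. Suppose that $F_i$ bounds a compact domain $D_i\subset S_i$ for infinitely many $i$. For any fixed $T$, the domain $D_i$ eventually contains the graph over $E\times[0,T]$ or over $E\times[-T,0]$. So $\mathbf M(D_i)\to\infty$. On the other hand, each $F_i$ is homologous to $E\times\{0\}$ through a chain of bounded mass. Using one fixed $D_{i_0}$, we see that $F_i$ bounds a chain of bounded mass. Replacing $D_i$ by this chain contradicts $\mathbf e(\Omega_i)\le1$.

So for large $i$, either $F_i$ separates $S_i$ into two unbounded parts or it does not separate. In the first case Lemma \ref{lem:twoends} gives the conclusion. In the second, the infinite cyclic covering of $S_i$ dual to $F_i$ has at least two ends. By Lemma \ref{lem:twoends} it is a product of a closed manifold and $\R$. Its quotient $S_i$ is then compact, which we have excluded.
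\end{proof}

\begin{lemma}\label{lem:cross}
If $\Omega$, $U$, $\Omega\cup U$ and $\Omega\cap U$ all have zero excess, then any component of $\partial\Omega$ and any component of $\partial U$ are equal or disjoint.
\end{lemma}

\begin{proof}
All four boundaries are smooth weighted minimal hypersurfaces. Let $x\in\partial\Omega\cap\partial U$. If $x$ lies on $\partial(\Omega\cup U)$ or on $\partial(\Omega\cap U)$, that hypersurface touches both $\partial\Omega$ and $\partial U$ from one side. By the strong maximum principle it agrees with both near $x$. Otherwise $\Omega$ and $U$ are complementary near $x$, and again their boundaries agree there. So $\partial\Omega\cap\partial U$ is open and closed in each of the two hypersurfaces.
\end{proof}

\begin{proposition}\label{prop:neighbor}
Let $\Sigma$ be a cylinder, $p\in\Sigma$, and $\nu$ either unit normal. Then $K_\nu=0$ along $\Sigma$. Moreover, there are cylinders containing normal graphs $f_i>0$ over an exhaustion of $\Sigma$, with $f_i\to0$ in $C^1_{\rm loc}$ and $|\nabla f_i(p)|=o(f_i(p))$.
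\end{proposition}

\begin{proof}
Let $\Sigma\subset\partial U$, where $\mathbf e(U)=0$. For small $r$, put $z=\exp_p(2r\nu)$, so that $d(z,\Sigma)=2r$. Let $\phi=\varphi(d(z,\cdot))$ be as in \eqref{bump} with $\delta=r$, and let $\psi_t=\psi+\gamma\log(1-t\phi)$. Then $\psi_t<\psi$ on $B_{4r}(z)$ and $\psi_t=\psi$ elsewhere. By \eqref{pert},
\begin{equation}\label{annulus}
\mC_\gamma(\psi_t)\ge0\ \text{ off }B_r(z),\qquad\mC_\gamma(\psi_t)>0\ \text{ on }B_{4r}(z)\setminus B_r(z).
\end{equation}

\medskip
\textbf{Claim 1:} There is a minimizer $\Omega_{r,t}$ for $\psi_t$ whose boundary meets $B_{4r}(z)$, such that $\Omega_{r,t}$, $\Omega_{r,t}\cup U$ and $\Omega_{r,t}\cap U$ have excess at most $C(r)t$.

Let $K$ be a large compact set. Let $P$ and $P_t$ be the perimeters in a neighborhood of $K$, weighted by $e^\psi$ and $e^{\psi_t}$. Let $\Omega$ minimize $P_t$ among sets that agree with $U$ outside $K$. Since $\Sigma$ meets $B_{4r}(z)$, the number $a=P(U)-P_t(U)$ is positive, and it does not depend on $K$. We have
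\[
P_t(\Omega)\le P_t(U)=P(U)-a\le P(\Omega)-a .
\]
Comparison with a sphere bounds the perimeter of $\Omega$ in $B_{4r}(z)$. Therefore
\[
a\le P(\Omega)-P_t(\Omega)\le C(r)t,\qquad P(\Omega)\le P(U)+C(r)t .
\]
Since $P(\Omega\cup U)+P(\Omega\cap U)\le P(\Omega)+P(U)$ and $U$ is minimizing, the last bound also holds for $\Omega\cup U$ and $\Omega\cap U$. The three boundaries differ from $\partial U$ by compactly supported cycles, and $\mathbf e(U)=0$. So all three sets have excess at most $C(r)t$. Let $K$ exhaust $N$ and use (F2). The inequality $\int_{\partial\Omega}(e^\psi-e^{\psi_t})\ge a$ passes to the limit, which proves the claim.

\medskip
Choose $t(r)>0$ so small that $C(r)t\to0$ and $\psi_t\to\psi$ smoothly whenever $r\to0$ and $t\le t(r)$.

\medskip
\textbf{Claim 2:} If $r$ is small and $t\le t(r)$, then $\partial\Omega_{r,t}$ meets $\overline B_r(z)$.

Suppose not, along a sequence with $r\to0$. Let $S$ be a component of $\partial\Omega_{r,t}$ meeting $B_{4r}(z)$. A subsequence of $\Omega_{r,t}$ converges to a set $\Omega_0$ with $p\in\partial\Omega_0$, such that $\Omega_0$, $\Omega_0\cup U$ and $\Omega_0\cap U$ have zero excess. By Lemma \ref{lem:cross}, $\Sigma$ is a component of $\partial\Omega_0$. So by (F2) the hypersurfaces $S$ converge to $\Sigma$ as in Lemma \ref{lem:neck}. They miss $B_r(z)$, so $\mC_\gamma(\psi_t)\ge0$ along them. By Lemma \ref{lem:neck} they are eventually flat walls, and so $\mC_\gamma(\psi_t)=0$ along them. This contradicts \eqref{annulus}.

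\medskip
Now let $t\to0$ with $r$ fixed. We obtain a set $U_r$ such that $U_r$, $U_r\cup U$ and $U_r\cap U$ have zero excess, and a component $\Sigma_r$ of $\partial U_r$ that meets $\overline B_r(z)$. As $\Sigma$ misses this ball, Lemma \ref{lem:cross} shows that $\Sigma_r\cap\Sigma=\emptyset$. Arguing as in Claim 2, the hypersurfaces $\Sigma_r$ converge to $\Sigma$ along a sequence $r\to0$, and they are eventually cylinders. Their graph functions $f_i$ do not vanish, and they are positive somewhere near $p$. So $f_i>0$.

Since $\nabla\psi$ vanishes on $\Sigma$ and on each $\Sigma_r$, we have $\nabla^2\psi(\nu,\nu)=0$ along $\Sigma$. Hence $\tr K_\nu=\Ric(\nu,\nu)=0$. The function $f$ from Lemma \ref{lem:field} is thus nonnegative and harmonic on $E\times\R$, so it is a positive constant. This gives $K_\nu=0$ and $|\nabla f_i(p)|=o(f_i(p))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cyl}]
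Let $\mP$ be the set of unit normals of cylinders, a subset of the unit tangent bundle. By (F2), each element of its closure $\overline\mP$ is normal to a totally geodesic component of the boundary of a set of zero excess. If a sequence in $\overline\mP$ converges to a normal of a cylinder, these components converge to that cylinder. By Lemma \ref{lem:neck} they are eventually cylinders. So $\mP$ is open in $\overline\mP$, that is, $\mP$ is locally closed.

Let $\nu\in\mP$ be based at $p$, and let $\sigma(s)=\exp_p(s\nu)$. By Proposition \ref{prop:neighbor} there are $s_i\downarrow0$ such that the distance from $\dot\sigma(s_i)$ to $\mP$ is $o(s_i)$. Nagumo's theorem \cite{Nag} states that if a smooth vector field is tangent in this sense to a locally closed set at each of its points, then each forward trajectory starting in the set stays in it for a positive time. So this holds for the geodesic flow and $\mP$.

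Let $\Sigma$ be the cylinder with normal $\nu$. Let $[0,T)$ be the maximal interval on which $\dot\sigma(s)\in\mP$, and let $\Sigma_s$ be the cylinder with normal $\dot\sigma(s)$. We claim that $\Phi(x,s)=\exp_x(s\nu)$ is a local isometry on the product $\Sigma\times[0,T)$.

To see this, let $\Pi_s$ be parallel transport along $\sigma$, and put $\Psi(Y,s)=\exp_{\sigma(s)}(\Pi_sY)$ for $Y\in T_p\Sigma$. Then $\Psi(\cdot,s)$ maps onto $\Sigma_s$. Along the geodesic $\tau\mapsto\Psi(\tau Y,s)$, the field $\partial_s\Psi$ is a Jacobi field with initial value $\dot\sigma(s)$ and initial derivative zero. The unit normal of $\Sigma_s$ is parallel along this geodesic. By Proposition \ref{prop:neighbor} and the Codazzi equation it is also a Jacobi field. So $\partial_s\Psi$ is this unit normal. Differentiating $|\partial_s\Psi|^2=1$ in $s$ and in $Y$ shows that $\nabla_s\partial_s\Psi=0$ at the regular points of $\Psi(\cdot,s)$, and hence everywhere, by density. Thus each geodesic normal to $\Sigma$ is normal to all the $\Sigma_s$. The Jacobi operator vanishes along these geodesics by Proposition \ref{prop:neighbor}, and $\Sigma$ is totally geodesic. This proves the claim.

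Suppose that $T<\infty$. Then $\dot\sigma(T)\in\overline\mP$, and $\Phi(\cdot,T)$ is a Riemannian covering of a component $\Sigma_T$ of the boundary of a set of zero excess. Since $\Sigma_T$ is two-sided, following its normal geodesics back for time $T$ gives a left inverse of $\Phi(\cdot,T)$. So $\Sigma_T$ is isometric to $\Sigma$, and it is a cylinder by Lemma \ref{lem:twoends}. Hence $\dot\sigma(T)\in\mP$, and Nagumo's theorem contradicts the maximality of $T$.

So $T=\infty$, and the same holds for $-\nu$. Therefore $\Phi:\Sigma\times\R=E\times\R^2\to N$ is a local isometry from a complete manifold, and so it is a Riemannian covering.
\end{proof}

\begin{remark}\label{rem:sharp}
For each $n\ge6$, Xu \cite{Xu} constructed complete metrics with uniformly positive bi-Ricci curvature on $\R\times\mathbb S^{n-2}\times\R$. They have the form
\[
dr^2+F(r)^2g_{\mathbb S^{n-2}}+G(r)^2dx^2;
\]
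see also \cite[Section 4]{CH}. The slice $\{x=0\}$ has two ends. The projection onto it is a $1$-Lipschitz retraction, and the slice carries no nonzero compactly supported cycle of top dimension. So it is absolutely area-minimizing. As $E\times\R^2$ has $C_2\le0$, the bound $n\le5$ in Theorem \ref{thm:cyl} cannot be raised.
\end{remark}

\begin{thebibliography}{99}

\bibitem{APX} G. Antonelli, M. Pozzetta and K. Xu, \emph{A sharp spectral splitting theorem}, arXiv:2412.12707.

\bibitem{BHJ} S. Brendle, S. Hirsch and F. Johne, \emph{A generalization of Geroch's conjecture}, Comm. Pure Appl. Math. 77 (2024), 441--456.

\bibitem{CJK} L. Caffarelli, D. Jerison and C. Kenig, \emph{Global energy minimizers for free boundary problems and full regularity in three dimensions}, Contemp. Math. 350 (2004), 83--97.

\bibitem{CMMR} G. Catino, L. Mari, P. Mastrolia and A. Roncoroni, \emph{Criticality, splitting theorems under spectral Ricci bounds and the topology of stable minimal hypersurfaces}, arXiv:2412.12631.

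\bibitem{CG} J. Cheeger and D. Gromoll, \emph{The splitting theorem for manifolds of nonnegative Ricci curvature}, J. Differential Geom. 6 (1971), 119--128.

\bibitem{CH} J. Chen and H. Hong, \emph{Intermediate curvature and splitting theorem}, arXiv:2604.26529.

\bibitem{Chen} S. Chen, \emph{A generalization of the Geroch conjecture with arbitrary ends}, Math. Ann. 389 (2024), 489--513.

\bibitem{CY} S.-Y. Cheng and S.-T. Yau, \emph{Differential equations on Riemannian manifolds and their geometric applications}, Comm. Pure Appl. Math. 28 (1975), 333--354.

\bibitem{CEM} O. Chodosh, M. Eichmair and V. Moraru, \emph{A splitting theorem for scalar curvature}, Comm. Pure Appl. Math. 72 (2019), 1231--1242.

\bibitem{CL} O. Chodosh and C. Li, \emph{Generalized soap bubbles and the topology of manifolds with positive scalar curvature}, Ann. of Math. 199 (2024), 707--740.

\bibitem{CLL} O. Chodosh, C. Li and Y. Liokumovich, \emph{Classifying sufficiently connected PSC manifolds in 4 and 5 dimensions}, Geom. Topol. 27 (2023), 1635--1655.

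\bibitem{CKL} J. Chu, K.-K. Kwong and M.-C. Lee, \emph{Rigidity on non-negative intermediate curvature}, arXiv:2208.12240.

\bibitem{Dr} A. Dranishnikov, \emph{On asymptotic inductive dimension}, JP J. Geom. Topol. 1 (2001), 239--247.

\bibitem{DK} C. Dru\c{t}u and M. Kapovich, \emph{Geometric Group Theory}, Amer. Math. Soc. Colloq. Publ. 63, 2018.

\bibitem{Eh} P. Ehrlich, \emph{Metric deformations of curvature I: local convex deformations}, Geom. Dedicata 5 (1976), 1--23.

\bibitem{FCS} D. Fischer-Colbrie and R. Schoen, \emph{The structure of complete stable minimal surfaces in 3-manifolds of nonnegative scalar curvature}, Comm. Pure Appl. Math. 33 (1980), 199--211.

\bibitem{Gr} M. Gromov, \emph{Four lectures on scalar curvature}, in Perspectives in Scalar Curvature, Vol. 1, World Scientific, 2023, 1--514.

\bibitem{GL} M. Gromov and H. B. Lawson, \emph{Positive scalar curvature and the Dirac operator on complete Riemannian manifolds}, Publ. Math. IH\'ES 58 (1983), 83--196.

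\bibitem{Kazdan} J. Kazdan, \emph{Deformation to positive scalar curvature on complete manifolds}, Math. Ann. 261 (1982), 227--234.

\bibitem{Liu} G. Liu, \emph{3-manifolds with nonnegative Ricci curvature}, Invent. Math. 193 (2013), 367--375.

\bibitem{Man} J. Manning, \emph{Geometry of pseudocharacters}, Geom. Topol. 9 (2005), 1147--1185.

\bibitem{MWY} L. Mazurowski, T. Wang and X. Yao, \emph{On the topology of manifolds with positive intermediate curvature}, arXiv:2503.13815.

\bibitem{Milnor} J. Milnor, \emph{A note on curvature and fundamental group}, J. Differential Geom. 2 (1968), 1--7.

\bibitem{Nag} M. Nagumo, \emph{\"Uber die Lage der Integralkurven gew\"ohnlicher Differentialgleichungen}, Proc. Phys.-Math. Soc. Japan 24 (1942), 551--559.

\bibitem{OAI} OpenAI, \emph{Positive scalar curvature and uniform codimension-two width}, preprint, 2026, github.com/openai/math.

\bibitem{Simon} L. Simon, \emph{Lectures on Geometric Measure Theory}, Proc. Centre Math. Anal. Austral. Nat. Univ. 3, 1983.

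\bibitem{Xu} K. Xu, \emph{Dimension constraints in some problems involving intermediate curvature}, arXiv:2301.02730.

\bibitem{Zhu} J. Zhu, \emph{Rigidity results for complete manifolds with nonnegative scalar curvature}, J. Differential Geom. 125 (2023), 623--644.

\end{thebibliography}

\end{document}
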